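# Maximal curves above the Giulietti–Korchmáros genus are quotients of the Hermitian curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge3$ and $q\ge n^3$. We prove that the $\mathbb F_{q^2}$-maximal curves with $2g-2>(q+1)^2/(n+1)+(n-3)(q+1)$ are exactly the quotients of the Hermitian curve by groups of order at most $n$. This classifies all maximal curves of genus greater than $(\frac12+o(1))q^{5/3}$. For $q=n^3$ the bound is the genus of the Giulietti–Korchmáros curve, so it cannot be improved. As consequences, we determine all limits of $g/q^2$ and prove that the maximal curve of third largest genus is unique for every $q\geq 27$.

## 1. Introduction

A smooth, projective, geometrically irreducible curve of genus $g$ over $\mathbb F_{q^2}$ is *maximal* if it has $q^2+1+2gq$ rational points. The Hermitian curve
$$\mathcal H:\ z_0^{q+1}+z_1^{q+1}+z_2^{q+1}=0$$
is maximal. So is its quotient by any subgroup of $\operatorname{Aut}\mathcal H=\mathrm{PGU}(3,q)$. The basic problems are to find the possible genera of maximal curves, to classify the curves of each genus, and to decide which of them come from $\mathcal H$. See [HKT, Chapter 10].

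### Previous results

- The largest genus is $q(q-1)/2$, attained only by $\mathcal H$ (Ihara [I], Rück–Stichtenoth [RS]).
- The second largest is $\lfloor (q-1)^2/4\rfloor$ (Fuhrmann–Torres [FT]). The curve is again unique, by Fuhrmann–Garcia–Torres [FGT] for odd $q$ and by [AT] and [HKT, Chapter 10] for even $q$.
- The third largest is $g_3=\lfloor(q^2-q+4)/6\rfloor$ (Korchmáros–Torres [KT2]). Uniqueness was known for $q\le 11$, and Beelen–Montanucci–Niemann [BMN] recently proved it in characteristic $3$.
- Tafazolian [T] classified the maximal curves of Frobenius dimension at least four whose genus exceeds the corresponding Halphen number. For $3\nmid q$ he determined the spectrum of genera above $\lfloor (q^2-2q+5)/8\rfloor$, apart from about $q/6$ values just below $g_3$.
- For $q=n^3$ with $n\ge3$, Giulietti and Korchmáros [GK] constructed a maximal curve of genus $\frac12(n^3+1)(n^2-2)+1$ that is not covered by $\mathcal H$.

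For these $q$, the largest genus of a maximal curve not covered by $\mathcal H$ was thus known only to lie between about $q^{5/3}/2$ and $q^2/6$. The problem of finding it is raised, for example, in [GS].

### New results

**Theorem.** *Let $n\geq3$ be an integer and $q\ge n^3$ a prime power. Then $G\mapsto\mathcal H/G$ is a bijection from the conjugacy classes of subgroups of $\mathrm{PGU}(3,q)$ of order at most $n$ onto the $\mathbb F_{q^2}$-isomorphism classes of maximal curves whose genus satisfies*
$$2g-2>\frac{(q+1)^2}{n+1}+(n-3)(q+1).\tag{1}$$

**Corollary 1.** *For $q\ge27$, every maximal curve with $2g\ge (q+1)^{5/3}+(q+1)^{4/3}$ is a Galois quotient of $\mathcal H$. If $q=n^3$ with $n\ge 3$, the largest genus of a maximal curve not covered by $\mathcal H$ is exactly $\frac12(n^3+1)(n^2-2)+1$.*

**Corollary 2.** *The limits of $g/q^2$ along sequences of maximal curves with $q\to\infty$ are exactly $0$ and the numbers $1/(2s)$, $s=1,2,3,\dots$*

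**Corollary 3.** *For $q\ge27$, the genera greater than $(q+1)^2/8+1$ of maximal curves are $q(q-1)/2$, $\lfloor(q-1)^2/4\rfloor$, and the following.*

| $q \bmod 3$ | genera |
|---|---|
| $0$ | $q(q-1)/6,\quad q(q-3)/6$ |
| $1$ | $q(q-1)/6$ |
| $2$ | $(q^2-q+4)/6,\quad (q^2-q-2)/6,\quad (q-1)(q-2)/6$ |

*Each is attained by exactly one maximal curve. In particular, the maximal curve of third largest genus is unique.*

The theorem does not cover $q<27$, and we do not claim that the threshold is optimal when $q$ is not a cube.

### Method

The curve $X$ lies on a surface $S$ of degree $s\le n$ (§3). Surfaces of small degree were used in [KT2], [BMN] and [T], for quadrics, cubics and surfaces of minimal degree respectively.

The new idea is to reconstruct a projective plane from the incidence relation between $S$ and its Frobenius conjugate $S'$. We show that the curves of this incidence relation are rational (§4). Those through a generic point of $S'$ become the lines through a point in a plane covering $S'$ (§§5–6). The conjugate of $X$ lifts to a Hermitian curve in this plane (§7), and the covering is Galois (§8).

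## 2. Preliminaries

Put $k=\overline{\mathbb F}_q$, $p=\operatorname{char}k$ and $d=q+1$. Let $F$ be the map raising projective coordinates to the $q$-th power. Write $x\cdot y=\sum x_iy_i$, and let $y^\perp$ be the hyperplane $\{x:x\cdot y=0\}$.

A point with coordinates in an extension of $k$ is *generic* in a $k$-variety $V$ if it lies over the generic point of $V$. If $V$ spans $\mathbb P^r$ and $y$ is generic in $V$, then $y^\perp$ contains no $k$-point.

**The natural embedding.** The Frobenius endomorphism of the Jacobian of a maximal curve is multiplication by $-q$ [FGT, Lemma 1.1]. Building on this, Korchmáros and Torres [KT1] proved that every maximal curve is $\mathbb F_{q^2}$-isomorphic to a smooth curve $X\subset\mathbb P^r$ of degree $d$ that spans $\mathbb P^r$ and lies on the Hermitian variety $x\cdot Fx=0$. If $r=2$, then $X=\mathcal H$.

Put $X'=F(X)$. This is a maximal curve with the same genus and the same properties, and $F(X')=X$. On $X\times X'$ the divisor of $x\cdot y$ contains the graphs $y=Fx$ and $x=Fy$. Comparing degrees, it equals their sum. Thus
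$$y^\perp|_X=q[F^{-1}y]+[Fy]\quad(y\in X'),\qquad x^\perp|_{X'}=q[F^{-1}x]+[Fx]\quad(x\in X).\tag{2}$$

**Surfaces.** We use the Hodge index theorem on smooth projective surfaces, and two consequences of it.

(H1) If $A^2\ge 0$ and $A'^2\ge0$, and both classes have positive intersection with some nef class, then $A\cdot A'\ge0$.

(H2) If $A,A',D$ are nef and $D^2>0$, then $(A\cdot A')D^2\le2(A\cdot D)(A'\cdot D)$.

To obtain (H2), apply the Cauchy–Schwarz inequality to the components of $A$ and $A'$ orthogonal to $D$.

**Lemma 2.1.** *Let $Z_0$ be an integral surface in a smooth projective threefold, and let $\pi:Z\to Z_0$ be the minimal resolution of its normalization. If an integral curve $C\subset Z$ does not map into the singular locus of $Z_0$, then $K_Z\cdot C\le\pi^*\omega_{Z_0}\cdot C$.*

*Proof.* We have $\pi^*\omega_{Z_0}=\omega_Z(D)$ with $D$ supported over the singular locus. The nonexceptional part of $D$ is the conductor, so it is effective. By minimality, $D\cdot E=-K_Z\cdot E\le0$ for each exceptional curve $E$. Negative definiteness of the exceptional intersection form gives $D\ge0$. Hence $D\cdot C\ge0$. ∎

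**Standing assumptions.** In §§3–7, $q\ge n^3\geq 27$, and $X\subset\mathbb P^r$ is a maximal curve satisfying (1), with $r\ge3$. Define $\gamma$ by $2g-2=d(\gamma-2)$. Then (1) says
$$\gamma>\frac d{n+1}+n-1,\qquad\text{and in particular}\quad\gamma>n^2.\tag{3}$$
Every statement proved below also holds with $X$ and $X'$ interchanged.

## 3. A surface of small degree

The right side of (1) is Halphen's bound. We prove the form of his theorem that we need.

**Proposition 3.1.** *The curve $X$ lies on a unique integral surface $S\subset\mathbb P^r$ of degree $s\le n$. It is smooth at the generic point of $X$. On the minimal resolution $\tilde S$ of its normalization,*
$$d(\gamma-s+2)\le X^2\le d^2/s.\tag{4}$$
*In particular $s\gamma\le q+(s-1)^2$.*

*Proof.* First let $\bar X\subset\mathbb P^3$ be any birational projection of $X$ of degree $d$. Put $m=\lfloor d/(n+1)\rfloor$, so that $m\ge n^2-n+1\ge3n-2$. By (1), $md\le2g-2$, and Clifford's theorem gives $h^0(\mathcal O_X(m))\le md/2+1$. Moreover
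$$m^2+6m+11>3(n+1)m+3n\ge3d,$$
so $\binom{m+3}3>md/2+1$. Hence a surface $\Sigma$ of least degree $D$ containing $\bar X$ has $D\le d/(n+1)$.

By minimality, $\Sigma$ is integral and is smooth at the generic point of $\bar X$. Let $C$ be the strict transform of $\bar X$ on the minimal resolution of the normalization of $\Sigma$. Lemma 2.1 gives $K\cdot C\le(D-4)d$. Adjunction and the Hodge index theorem then give
$$d(\gamma-D+2)\le C^2\le d^2/D.\tag{5}$$
So $\gamma\le d/D+D-2$. By convexity, this contradicts (3) when $n+1\le D\le d/(n+1)$. Therefore $D\le n$.

Now choose general coordinates, and let $X_j\subset\mathbb P^j$ be the projection of $X$ to $x_0,\dots,x_j$. We show by induction that $X_j$ lies on an integral surface $S_j$ of degree at most $n$, starting with $S_2=\mathbb P^2$.

By the first part, a nonzero form in $x_0,x_1,x_2,x_{j+1}$ of degree at most $n$ vanishes on $X$. It does not vanish on the cone over $S_j$ in $\mathbb P^{j+1}$. Otherwise its coefficients as a polynomial in $x_{j+1}$ would vanish on the plane curve $X_2$, which has degree $d>n$. So $X_{j+1}$ lies on an integral surface $S_{j+1}$ of degree at most $n^2$.

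A general projection to $\mathbb P^3$ preserves the degrees of $S_{j+1}$ and $X_{j+1}$. The projected curve also lies on an integral surface of degree at most $n$. Since $d>n^3$, Bézout's theorem shows that the two surfaces in $\mathbb P^3$ coincide. Hence $\deg S_{j+1}\le n$.

Take $S=S_r$. Uniqueness follows from Bézout's theorem. A general projection maps $S$ finitely and birationally onto the surface $\Sigma$ above. This gives the smoothness assertion, and (5) becomes (4). ∎

We have $s\ge2$ because $r\geq3$. The surface attached to $X'$ is $S'=F(S)$, and $F(S')=S$ by uniqueness. Let $H$ be the hyperplane class, and put
$$C_y=S\cap y^\perp\quad(y\in S'),\qquad C'_x=S'\cap x^\perp\quad(x\in S).$$
We use the same symbols for the corresponding divisors on the resolutions.

**Lemma 3.2.** *Let $y$ be generic in $X'$ or in $S'$. Then the divisor $C_y$ on $\tilde S$ is geometrically integral. It maps birationally to a curve of degree $s$ spanning $y^\perp$.*

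*If $y$ is generic in $X'$, every hyperplane other than $y^\perp$ meets $X$ at $F^{-1}y$ with multiplicity at most $s$.*

*Proof.* Let $y$ be generic in $X'$, and put $P=F^{-1}y$. A geometric component $A$ of $C_y$ is not defined over $k$. It therefore moves in an algebraic family, so it is nef and $A\cdot H>0$. By (H2), (3) and (4),
$$A\cdot X\ge\tfrac12(\gamma-s+2)\,A\cdot H>4\,A\cdot H .$$
By (2), all but at most one of these intersections occur at $P$. Hence $(A\cdot X)_P>A\cdot H$.

Suppose $A_1,A_2$ are distinct components with $A_1\cdot H\le A_2\cdot H$. Then
$$A_1\cdot H\ge A_1\cdot A_2\ge\min_i\,(A_i\cdot X)_P>A_1\cdot H,$$
which is absurd. So $C_y$ is geometrically irreducible. It is reduced because it meets $X$ transversally at $Fy$. Geometric integrality is an open condition, so it also holds for $y$ generic in $S'$.

In both cases $C_y$ is not defined over $k$, so it does not lie over the singular locus of $S$. If a second hyperplane contained $C_y$, the ratio of the two linear forms would be regular on $\tilde S$, hence constant. This is impossible because $S$ spans $\mathbb P^r$.

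Finally, if $y\in X'$ is generic and another hyperplane meets $X$ at $P$ with multiplicity $\mu$, then $\min(\mu,q)\le H\cdot C_y=s$. Thus $\mu\le s$. ∎

## 4. The curves $C_y$ are rational

Let $y$ be a smooth point of $S'$ with $C_y$ geometrically integral. Let $W_y$ be the three-dimensional vector space underlying the tangent plane of $S'$ at $y$. The pencil $W_y/y$ of linear forms on $C_y$ defines a map
$$\varphi_y:C_y\dashrightarrow\mathbb P(W_y/y)\cong\mathbb P^1,\qquad x\mapsto (W_y\cap x^\perp)/y .$$
It sends $x$ to the tangent direction of $C'_x$ at $y$. It is nonconstant because $C_y$ spans $y^\perp$.

**Proposition 4.1.** *The map $\varphi_y$ is birational if $y$ is generic in $X'$ or in $S'$. If $y$ is generic in $X'$, then $C'_{Fy}$ is smooth at $y$. Moreover $s\gamma\geq q$.*

*Proof.* **Step 1: intersection numbers.** Let $T$ be a smooth projective curve over $k$. Let $y:T\to S'$ be a nonconstant morphism such that $\varphi_y$ is defined at the generic point, and let $e$ be its degree there. Put $\delta=\deg y^*\mathcal O(1)$. *In this proof, degrees of bundles on $T$ and intersection numbers are divided by $\delta$.*

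The spaces $W_y$ extend to a subbundle $W\subset\mathcal O_T^{r+1}$. Write $\deg W=-w$. A general projection to $\mathbb P^3$ embeds $W$ as a subbundle of $\mathcal O_T^4$. The gradient of the projected surface gives a nonzero map $\mathcal O_T^4/W\to y^*\mathcal O(s-1)$. Hence
$$w+1\le s.$$

Let $\mathcal C$ be a resolution of the surface $\{x\cdot y(t)=0\}\subset\tilde S\times T$. Let $f$ be the pullback to $\mathcal C$ of $y^*\mathcal O(1)$. Then
$$H^2=H\cdot f=s,\qquad f^2=0,$$
and $D\cdot f$ is the degree of a divisor $D$ on the generic fibre.

After blowing up, the evaluation map $W/y\to\mathcal O_{\mathcal C}(H)$ has image $\mathcal O(H-\Phi)$ for an effective divisor $\Phi$. The kernel of $W\to\mathcal O(H-\Phi)$ is a rank two subbundle of a trivial bundle. Its dual determinant
$$\xi=H-\Phi+wf$$
is therefore nef, and $\xi\cdot f=e$. Since $W/y$ comes from $T$, we have $0=c_2(W/y)=(f-\xi)\cdot(\xi-wf)$. Consequently
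$$\xi^2=(w+1)e,\qquad \xi\cdot H=s(w+1)-\Phi\cdot H,\qquad\xi\cdot\Phi=\xi\cdot H-e.\tag{6}$$
As $H$ and $\xi$ are nef, it follows that
$$\Phi\cdot H\le s^2,\qquad \xi\cdot\Phi\le s^2.\tag{7}$$

**Step 2: $y$ generic in $X'$.** Take $T$ to be a finite cover of $X'$. Let $\Lambda\subset W$ be the pullback of the rank two bundle of tangent lines to $X'$. Since $X'$ is smoothly embedded, $\deg\Lambda=-(2g-2+2d)/d=-\gamma$.

The zero divisor of $\Lambda/y\to\mathcal O(H)$ has the form $\Phi+M$, where
$$M\ge0,\qquad M\cdot f=e,\qquad \Phi+M\equiv H+(\gamma-1)f,\qquad(\Phi+M)\cdot H=s\gamma .$$
Choose $T$ large enough that the generic fibre of $\mathcal C$ is smooth and all horizontal components of $\Phi+M$ are sections. Along a section $\Sigma\subset M$, the kernel defining $\xi$ equals $\Lambda$. Thus $\xi\cdot\Sigma=\gamma$.

By (2), $Fy$ is a smooth point of $C_y$ and is orthogonal to $\Lambda$. It gives a section in $\Phi+M$ of $H$-degree $q$. Since $q>s^2$, (7) shows that this section lies in $M$ and not in $\Phi$. So $Fy$ is not orthogonal to $W_y$, which means that $C'_{Fy}$ is smooth at $y$. Together with Proposition 3.1, we also get
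$$0\le\Delta:=s\gamma-q\le(s-1)^2 .$$

Suppose $e\ge2$. Then $M$ contains $e-1$ further sections, counted with multiplicity. Let $\Sigma$ be one with least $H$-degree $h$, and let $x_0\in S(k(T))$ be the corresponding point. Then
$$(e-1)h+\Phi\cdot H\le\Delta.\tag{8}$$
We show that $\gamma\le s^2$, contradicting (3).

If $x_0$ is not orthogonal to $W_y$, then $\Lambda$ is the kernel of $W\to x_0^*\mathcal O(1)$. Hence $\gamma\le w+h\le s-1+(s-1)^2<s^2$.

Now suppose $x_0$ is orthogonal to $W_y$. Let $m$ be the multiplicity of $C_y\subset\mathbb P^r$ at $x_0$. The preimage of $x_0$ on the normalization of $C_y$ is a divisor $D_0$ of degree $m$, and it is contained in $\Phi$. Using (8) for the last inequality, we obtain
$$e+m\le s,\qquad\Phi\cdot H\ge mh,\qquad eh\le\Delta.\tag{9}$$

Take three general linear forms over $k$. Their linear combinations vanishing at $x_0$ form a rank two bundle $U$ on $T$ of degree $-h$. After further blowing up, $U\to\mathcal O(H)$ has image $\mathcal O(H-D)$ with $D\geq0$. The common zero space of the three forms misses the cone over $C_y$ with vertex $x_0$. So $D$ restricts to $D_0$ on the generic fibre. In particular $D\cdot f=m$ and $\xi\cdot D\ge\xi\cdot\Sigma=\gamma$. Put
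$$A=\xi-\tfrac{w+1}2f,\qquad A'=H-D+\tfrac h2f .$$
Then $A^2=0$ by (6), and $A'^2=0$ because $c_2(U)=0$. Also $A\cdot f=e>0$ and $A'\cdot f=s-m>0$. By (H1), $A\cdot A'\ge0$. Expanding with (6) and (9) gives
$$\gamma\le\xi\cdot D\le\frac{(s+m)(w+1)}2+\frac{eh}2-\Phi\cdot H\le\frac{s^2}2+\frac{eh}2+m\Big(\frac s2-h\Big).$$
If $h\ge s/2$, the right side is at most $(s^2+\Delta)/2<s^2$. If $h<s/2$, it is at most $s^2/2+(e+m)s/2\le s^2$. This is the desired contradiction, so $e=1$.

**Step 3: $y$ generic in $S'$.** Let $T$ be the normalization of a general hyperplane section of $S'$. Then $\delta=s$, and $e$ is the degree of $\varphi_y$ at the generic point of $S'$. By Step 2, the hyperplane meets $X'$ in $d$ points $y_i$ at which $S'$ is smooth, $C_{y_i}$ is integral and $\varphi_{y_i}$ has degree one.

Suppose $e\ge2$. In the fibre of $\mathcal C$ over $y_i$, the strict transform of $C_{y_i}$ has multiplicity one, and $\xi$ has ordinary degree one on it. So the fibre has another component $E_i$ with $\xi\cdot E_i\ge1/s$. This component is exceptional, so $H\cdot E_i=f\cdot E_i=0$. Then $\Phi\cdot E_i=-\xi\cdot E_i<0$, and $E_i$ is a component of $\Phi$. Now (7) gives $d/s\le s^2$, contradicting $d>n^3$. ∎

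## 5. A ruled surface

Let $x$ be generic in $S$. By Proposition 4.1, the normalization of $C'_x$ is a map
$$\psi:\mathbb P^1\to S'$$
over $k(x)$, given by forms of degree $s$. Its image meets $X'$ only at generic points of $X'$, where $S'$ is smooth. Let $B$ be a binary form of degree $d$ with divisor $\psi^*X'$. The image of this divisor under $\psi$ is $x^\perp|_{X'}$.

Fix a generic point $y$ of $S'$, and put $\Omega=\overline{k(y)}$. Choose a basis $y,e_0,e_1$ of $W_y$. The inverse of $\varphi_y$ is a vector $x(u)$ of forms of degree $s$ in $u=(u_0,u_1)$, with no common zero, such that
$$x(u)\cdot y=0,\qquad x(u)\cdot(u_0e_0+u_1e_1)=0 .$$
Over $K=\Omega(u_1/u_0)$, the pair $(x(u),y)$ has transcendence degree $3$ over $k$. So $x=x(u)$ is generic in $S$, and $y$ is transcendental over $k(x)$. We apply the notation $\psi,B$ to this $x$.

Each point $x_i\in C_y\cap X$ is generic in $X$. Hence $y$ is a generic point of $C'_{x_i}$ over $k(x_i)$, and in particular a smooth point of it. If $y^\perp$ were tangent to $X$ at $x_i$, then $C'_{x_i}$ would lie in a linear space of codimension two, contrary to Lemma 3.2. So there are $d$ distinct points
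$$x_i=x(u^{(i)}),\qquad i=1,\dots,d.$$
By symmetry, $B$ has distinct roots.

**Lemma 5.1.** *There are an integer $\nu$ with $1\le\nu\le s$ and a coordinate $v$ on $\mathbb P^1_K$ in which $\psi$ and $B$ take the form*
$$\begin{aligned}\Psi(u,v)&=y\,v^s+c_1(u)v^{s-1}+\dots+c_s(u),\\ B(u,v)&=v^{q+1}+a_2(u)v^{q-1}+\dots+a_{q+1}(u).\end{aligned}\tag{10}$$
*Here $v$ has weight $\nu$, and $a_j$ and the entries of $c_j$ are forms of degree $j\nu$ over $\Omega$. For each $i$, the map $\Psi(u^{(i)},\cdot)$ is the normalization of $C'_{x_i}$, and there is $\alpha_i\in\Omega$ with*
$$B(u^{(i)},v)=v(v-\alpha_i)^q,\qquad\Psi(u^{(i)},\alpha_i)=F^{-1}x_i\ \text{ in }\mathbb P^r.\tag{11}$$

*Proof.* Over $\Omega$, consider the integral surface
$$Z_0=\{(u,y')\in\mathbb P^1\times\tilde S':x(u)\cdot y'=0\}.$$
It has degree $s$ over $\tilde S'$. It contains $E=\mathbb P^1\times\{y\}$ and is smooth at the points $(u^{(i)},y)$.

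Let $Z$ be the minimal resolution of its normalization. The generic fibre of $Z\to\mathbb P^1$ is $\mathbb P^1_K$, and $E$ lifts to a section. Since $\omega_{Z_0}$ has degree $s-2$ on $E$, Lemma 2.1 gives $\nu:=-E^2\le s$. Also $\nu>0$, because the generically finite map $Z\to S'$ contracts $E$.

In each fibre, contract all components except the one meeting $E$. We obtain a $\mathbb P^1$-bundle $P$, isomorphic to $Z$ near $E$, and $P\setminus E$ is the total space of $\mathcal O(\nu)$. Let $v$ be its fibre coordinate. The rational map $\Psi:P\dashrightarrow S'$ is regular along $E$ and sends $E$ to $y\notin X'$. So the closure of the divisor of $B$ misses $E$. This gives (10), except for a term $a_1v^q$. We remove that term by translating $v$, using $q+1=1$ in $k$.

The fibre of $P$ over $u^{(i)}$ maps birationally onto $C'_{x_i}$, which has degree $s$. So $\Psi$ has no base point on this fibre. The curve $C'_{x_i}$ is smooth at $Fx_i$ by (2), and at $F^{-1}x_i$ by Proposition 4.1. Hence (2) gives $B(u^{(i)},v)=(v-\beta_i)(v-\alpha_i)^q$ with $\alpha_i$ mapping to $F^{-1}x_i$. Finally $\beta_i=0$ because $a_1=0$. ∎

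By (11), the forms $a_2,\dots,a_{q-1}$ each have $q+1$ zeros. Therefore
$$a_j=0\qquad\text{if }2\le j\le q-1\text{ and }j\nu\le q.\tag{12}$$

**Lemma 5.2.** *There is a divisor $Q\ge2s$ of $q$ such that, in every projective coordinate $t$ over every extension of $k(x)$, the polynomial $B(t)$ involves only exponents congruent to $0$ or $1$ modulo $Q$.*

*Proof.* Put $J=\lfloor q/s\rfloor$, so $2s\le J<q$. Let $Q$ be the least power of $p$ greater than $J$. By (12), $a_2=\dots=a_J=0$. This condition is preserved by affine changes of $v$.

Let $t$ be a coordinate over $k(x)$, and let $t_y$ be the parameter of $y$. In the coordinate $1/(t-t_y)$, the coefficients of $B$ are, up to a common factor, the Hasse derivatives $(D^{(j)}B)(t_y)$. Since $t_y$ is transcendental over $k(x)$, we get $D^{(j)}B=0$ for $2\le j\le J$.

So every exponent $i$ in $B(t)$ satisfies $\binom ij\equiv0\pmod p$ for these $j$. By Lucas's theorem, $i\equiv0$ or $1\pmod Q$. In homogeneous terms,
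$$B=t_0B_0(t_0^Q,t_1^Q)+t_1B_1(t_0^Q,t_1^Q),$$
and this shape is invariant under $\mathrm{GL}_2$. ∎

Every root of a nonzero form of this shape has multiplicity $\equiv 0$ or $1\pmod Q$. We will apply this to reductions of $B$.

## 6. One can take $\nu=1$

Let $R\supset k$ be a complete discrete valuation ring with algebraically closed residue field, whose fraction field contains $k(x)$. After a finite extension of $R$, every model of a curve is dominated by a regular semistable model (see [L]). We may therefore assume that the roots of $B$ are rational and that $\psi$ extends to a morphism $\mathcal Z\to S'$. Here $\mathcal Z$ is a regular model of $\mathbb P^1$ whose special fibre is a reduced tree of projective lines.

The $(-1)$-curves of the special fibre are the leaves of the tree. Blowing down repeatedly, we may assume that $\psi$ contracts no leaf.

**Lemma 6.1.** *Let $z$ be a closed point of the special fibre such that $\bar y=\psi(z)$ is generic in $X'$. Then the special fibre is smooth at $z$, and the restriction of $\psi$ to it is unramified at $z$.*

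*Proof.* Let $\bar x$ be the specialization of $x$.

Suppose first that $\bar x=F\bar y$. By Proposition 4.1, the scheme $x^\perp\cap S'_R$ is smooth over $R$ at $\bar y$. Over a neighbourhood of $\bar y$, the map from $\mathcal Z$ is a proper birational morphism of regular surfaces that contracts no $(-1)$-curve. It is therefore an isomorphism there, and the claim follows.

Now suppose $\bar x\ne F\bar y$. By Lemma 3.2, $\bar x^\perp$ meets $X'$ at $\bar y$ with multiplicity at most $s$. Let $\Gamma$ be the connected component of $\psi^{-1}(\bar y)$ containing $z$, and let $\rho$ be the number of roots of $B$ specializing into $\Gamma$. Then $\rho\le s$.

Let $\eta$ be a local equation of $X'$ in $S'$ at $\bar y$. No component of the special fibre maps onto $X'$, since $d>s$. So near $\Gamma$, the divisor of $\psi^*\eta$ is the sum of $\rho$ sections and an effective divisor $V$ whose components are exactly the curves in $\Gamma$.

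Assume that $\Gamma$ is a union of components. It is not the whole fibre. Let $\ell\ge1$ be the number of nodes joining it to the rest $\Gamma^c$ of the fibre. Then
$$0=\operatorname{div}(\psi^*\eta)\cdot\Gamma=\rho-V\cdot\Gamma^c\le\rho-\ell ,$$
so $\ell\le\rho\le s$.

The curve $\Gamma^c$ consists of $\ell$ subtrees. For each subtree, contract the fibre onto the adjacent component of $\Gamma$. The number of roots specializing into the subtree becomes the multiplicity of a point in a reduction of $B$. By Lemma 5.2, it is $\equiv0$ or $1\pmod Q$. Counting all $q+1$ roots gives
$$\rho+\ell'\equiv1\pmod Q\qquad\text{for some }0\le\ell'\le\ell .$$
Since $1\le\rho+\ell'\le2s\le Q$, we get $\rho=1$, and hence $\ell=1$. But a subtree attached at a single node contains a leaf of the whole tree, and no leaf is contracted. This is a contradiction.

Hence $\Gamma=\{z\}$ and $V=0$. Since $\psi^*\eta$ vanishes at $z$, a section passes through $z$, so the fibre is smooth there. The restriction of $\psi^*\eta$ to the fibre has order $\rho$ at $z$. We have $1\le\rho\le s$, and $\rho\equiv 0$ or $1\pmod Q$ by Lemma 5.2. So $\rho=1$, and $\psi$ is unramified at $z$. ∎

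**Proposition 6.2.** *Lemma 5.1 holds with $\nu=1$.*

*Proof.* The vector $c_1(u)$ is tangent to $C'_{x(u)}$ at $y$. Hence
$$c_1(u)\equiv\theta(u)(u_0e_0+u_1e_1)\pmod y$$
for a form $\theta$ of degree $\nu-1$. We have $\theta(u^{(i)})\ne0$, since $y$ is a smooth point of $C'_{x_i}$. It suffices to prove that $\theta^j$ divides $c_j$ and $a_j$ for all $j$, for then we can replace $v$ by $v/\theta$.

Fix $u^*\in\mathbb P^1(\Omega)$ and give $K$ the corresponding valuation. Dehomogenize by a linear form not vanishing at $u^*$.

*Claim. Over some valued extension of $K$, there is a coordinate $v'$ in which*
$$\psi=y\,v'^s+c'_1v'^{s-1}+\dots+c'_s,$$
*where all $c_j'$ are integral and the reduction of $c'_1$ is not a multiple of $y$.*

It is enough to find a model $\mathbb P^1$ over the valuation ring on which $\psi$ is regular and unramified at the specialization of $t_y$. We then move $t_y$ to infinity. The point $x^*=x(u^*)$ lies on $y^\perp$, so it is not a $k$-point. There are two cases.

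*Case 1: $x^*$ is generic in $S$.* The valuation is trivial on $k(x)$, and reduction identifies $k(x)$ with $k(x^*)$. Use the model obtained from $\mathbb P^1_{k(x)}$ by base change. The specialization $t^*$ of $t_y$ satisfies $\psi(t^*)=y$.

Suppose $\psi$ is ramified at $t^*$. As $\psi$ is birational onto its image, $t^*$ is algebraic over $k(x^*)$. So $k(x^*,t^*)$ is a finite extension of $k(y)\cong k(S')$. Extend to it the discrete valuation of $k(S')$ defined by $X'$, and form a model $\mathcal Z$ for this new valuation. The section $t^*$ specializes to a point whose image is generic in $X'$. By Lemma 6.1, $\mathcal Z\to S'_R$ is unramified at that point. The unramified locus is open, so $\psi$ is unramified at $t^*$, a contradiction.

*Case 2: $x^*$ has transcendence degree one over $k$.* The valuation restricts to a nontrivial discrete valuation of $k(x)$, whose residue field has transcendence degree one. Form a model $\mathcal Z$ over an extension $R$ whose residue field $\kappa$ is the algebraic closure of that field. Embed $K$ and $\operatorname{Frac}R$ in a common valued extension of $k(x)$.

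The specialization of $t_y$ maps to $y$, which has transcendence degree two. So it lies over the generic point of a component $A$ of $\mathcal Z_\kappa$, and the curve $\psi(A)$ dominates $S'$.

Spread $\psi(A)$ out to a flat family over a smooth projective $k$-curve. The total space maps onto $S'$, so it contains a curve mapping onto $X'$. That curve is not in a fibre, because the fibres have degree at most $s<d$. Thus $\psi(A)$ contains a $\kappa$-point that is generic in $X'$. By Lemma 6.1, $\psi|_A$ is unramified somewhere, hence at the generic point of $A$. Contracting the other components gives the required model. This proves the claim.

The roots of $B$ are integral in the coordinate $v'$. Otherwise a point of $X'$ would specialize to $y$. Write $v=\lambda v'+\mu$. Then $c'_1\equiv c_1/\lambda\pmod y$, so $\theta/\lambda$ is a unit. The $q+1$ roots sum to zero in the coordinate $v$, so $\mu/\lambda$ is integral.

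Therefore $v/\theta$ and $v'$ differ by an invertible affine transformation over the valuation ring. It follows that $c_j/\theta^j$ and $a_j/\theta^j$ are integral at $u^*$. As $u^*$ was arbitrary, they are forms. ∎

## 7. The Hermitian curve

Call a morphism $\Psi:\mathbb P^2_\Omega\to S'_\Omega$ a *uniformization* if it is given by forms of degree $s$ without common zero and $\Psi(\mathcal H)=X'$.

**Proposition 7.1.** *There is a separable uniformization.*

*Proof.* Take $\nu=1$ in (10). Then $\Psi$ is given by forms of degree $s$ in $(u_0,u_1,v)$. By the construction in Lemma 5.1, it has degree $s$ onto $S'$, which also has degree $s$. A base point would make the product of these two degrees less than $s^2$. So $\Psi$ is a finite morphism. It is étale at $o=(0:0:1)$ because $\theta$ is now a nonzero constant.

By (12),
$$B=v^{q+1}+a_q(u)v+a_{q+1}(u).$$
Call a form *sesquilinear* if it has the shape $\sum m_{ij}t_i^qt_j$. This shape is preserved by linear changes of variables. We have just shown that the binary form cutting out $X'$ on a generic $C'_x$ is sesquilinear. By symmetry, so is the form cutting out $X$ on $C_y$, whose roots are the $u^{(i)}$.

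Change the basis $e_0,e_1$ so that three of these roots are $0,1,\infty$. The form is then proportional to $u_0^qu_1-u_0u_1^q$, and the $u^{(i)}$ are the points of $\mathbb P^1(\mathbb F_q)$. By (11),
$$a_{q+1}=c\,(u_0^qu_1-u_0u_1^q),\qquad a_q(u^{(i)})=-\alpha_i^q .$$
Here $c\neq0$, because $B$ has distinct roots for generic $u$.

Let $x^\flat(u)$ be obtained from $x(u)$ by taking $q$-th roots of the coefficients. It parametrizes a curve on $F^{-1}(S)=S'$, and $x^\flat(u^{(i)})=F^{-1}x_i$. The form $x(u)\cdot x^\flat(u)$ has degree $2s<d$ and vanishes at every $u^{(i)}$. So it is zero, and $u\mapsto(u,x^\flat(u))$ is a section of the surface
$$\{(u,y')\in\mathbb P^1\times S':x(u)\cdot y'=0\}.$$

This surface is smooth at $(u^{(i)},F^{-1}x_i)$ by Proposition 4.1, and its normalization is the blow-up of $\mathbb P^2$ at $o$. The section therefore lifts, giving a map $\lambda:\mathbb P^1\to\mathbb P^2$ with
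$$\Psi\circ\lambda=x^\flat,\qquad\lambda(u^{(i)})=(u^{(i)}:\alpha_i).$$
Both $\Psi$ and $x^\flat$ are given by forms of degree $s$ without common zero, so $\lambda$ has degree one. Thus $\lambda(u)=(u_0:u_1:\alpha(u))$ for a linear form $\alpha$.

The form $a_q+\alpha^q$ has degree $q$ and has $q+1$ zeros, so it vanishes. We conclude that
$$B=(v-\alpha(u))^q\,v+c\,(u_0^qu_1-u_0u_1^q).$$
This is a sesquilinear form with invertible matrix. By the Lang–Steinberg theorem, a linear change of variables turns it into $z_0^{q+1}+z_1^{q+1}+z_2^{q+1}$. By the definition of $B$, the map $\Psi$ sends the curve $B=0$ onto $X'$. ∎

A uniformization has degree $s$, and so does its restriction $\mathcal H\to X'$. Since $S'$ is smooth at the generic point of $X'$, the curve $\mathcal H$ is the only curve that it maps onto $X'$.

**Lemma 7.2.** *Let $\Psi_1,\Psi_2$ be uniformizations, let $y\in S'(\Omega)$ be a sufficiently general point, and let $z_i\in\Psi_i^{-1}(y)$. Then there is $\sigma\in\mathrm{PGU}(3,q)$ with $\Psi_2\circ\sigma=\Psi_1$ and $\sigma(z_1)=z_2$.*

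*Proof.* For a uniformization $\Psi$, define $\bar\Psi:\mathbb P^2\to S$ by raising its coefficients to the $q$-th power, so that $\bar\Psi F=F\Psi$. We first show that
$$\zeta\cdot z=0\ \Longrightarrow\ \bar\Psi(\zeta)\cdot\Psi(z)=0.\tag{13}$$

Let $\zeta=FP$ with $P\in\mathcal H$. By (2), the form $z\mapsto F\Psi(P)\cdot\Psi(z)$ vanishes on $\mathcal H$ to order at least $q$ at $P$. The line $\zeta^\perp$ has contact at least $q$ with $\mathcal H$ at $P$, so the form vanishes to order at least $q$ on that line as well. Its degree is $s<q$, so it vanishes on the whole line. Thus (13) holds for $\zeta\in\mathcal H$. For general $z$, the line $z^\perp$ contains $d>s$ points of $\mathcal H$, so (13) holds for all $\zeta\in z^\perp$. This proves (13).

Choose $y$ such that $C_y$ is integral of degree $s$, and such that the same holds for $C'_x$ when $x$ is general on $C_y$. This is possible by Lemma 3.2. By (13) and comparison of degrees, $\bar\Psi_i$ maps the line $z_i^\perp$ birationally onto $C_y$. Likewise, for $\zeta$ the generic point of $z_i^\perp$, the map $\Psi_i$ sends $\zeta^\perp$ birationally onto $C'_{\bar\Psi_i(\zeta)}$. Hence, writing $\times$ for the cross product,
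$$z\longmapsto\big(\bar\Psi_i(z\times z_i),\ \Psi_i(z)\big)$$
is a birational map from $\mathbb P^2$ to the surface $\{(x,y')\in C_y\times S':x\cdot y'=0\}$.

This surface does not depend on $i$. We obtain a birational self-map $\sigma$ of $\mathbb P^2$ with $\Psi_2\circ\sigma=\Psi_1$. Since the $\Psi_i$ are finite and $\mathbb P^2$ is normal, $\sigma$ is an automorphism. It takes lines through $z_1$ to lines through $z_2$, so $\sigma(z_1)=z_2$. It preserves $\mathcal H$, the only curve over $X'$, so $\sigma\in\mathrm{PGU}(3,q)$. ∎

## 8. Proof of the theorem

**Every maximal curve satisfying (1) is a quotient.** By symmetry it suffices to treat $X'$, and we may assume $r\ge3$. Let $\Psi$ be a separable uniformization, and put
$$G=\{\sigma\in\mathrm{PGU}(3,q):\Psi\circ\sigma=\Psi\}.$$
By Lemma 7.2, $G$ is transitive on a general fibre of $\Psi$, so $|G|=s\le n$. The induced map $\mathcal H/G\to X'$ has degree one, so it is an isomorphism over $\Omega$.

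Since $g\ge2$, this isomorphism is defined over $k$. Frobenius acts as $-q$ on both Jacobians, so the isomorphism and its conjugate over $\mathbb F_{q^2}$ induce the same map of Jacobians. In genus at least two, this forces them to be equal. Thus $X'\cong\mathcal H/G$ over $\mathbb F_{q^2}$.

**Every quotient by a group of order $m\le n$ satisfies (1).** For $\sigma\neq1$, the fixed scheme of $\sigma$ on $\mathcal H$ is cut out by the three quadratic entries of $z\times\sigma z$. These are not all proportional, so the fixed scheme has length less than $2d$. The degree of the different of $\mathcal H\to\mathcal H/G$ is the sum of these lengths. The Hurwitz formula therefore gives
$$d(q-2m)\le m(2g-2)\le d(q-2),\tag{14}$$
and the first inequality is strict if $m>1$. Writing $2g-2=d(\gamma-2)$, we get $\gamma>q/n$ in all cases. The inequality $q/n\ge d/(n+1)+n-1$ is equivalent to $q\ge n^3$. So (1) holds.

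**The quotient determines the conjugacy class.** We may assume $X'\not\cong\mathcal H$. Let $\pi:\mathcal H\to X'$ be a quotient map over $\mathbb F_{q^2}$, with group $G$ of order $m\le n$. We show that $\pi$ extends to a uniformization. The device of extending a covering by forms of low degree also appears in [MW].

By (14), $m(\gamma-2)\le q-2$. On the other hand, $s\gamma\ge q$ and $\gamma>2s$ give $(s+1)(\gamma-2)>q-2$. So $m\le s$.

Let $P$ be a rational point of $\mathcal H$. By (2), $\mathcal O_{X'}(1)=\mathcal O(d\,\pi(P))$, and $d\,\sigma(P)$ is a line section of $\mathcal H$ for each $\sigma\in G$. Hence $\pi^*\mathcal O(1)=\mathcal O_{\mathcal H}(m)$. So $\pi$ extends to a rational map $\Psi:\mathbb P^2\dashrightarrow\mathbb P^r$ given by forms of degree $m$ with no common zero on $\mathcal H$.

A form of degree less than $d$ that vanishes on $\mathcal H$ is zero. Since $2m<d$, it follows that $\Psi$ is $G$-invariant. Since $S'$ is cut out set-theoretically by forms of degree $s$, and $sm<d$, it also follows that $\Psi$ maps into $S'$. The image is unirational and contains $X'$, so it is dense in $S'$. Therefore
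$$ms\le(\deg\Psi)\,s\le m^2.$$
Hence $m=s$, equality holds throughout, and $\Psi$ has no base point. So $\Psi$ is a uniformization whose group of deck transformations is $G$. By Lemma 7.2, any two such groups are conjugate in $\mathrm{PGU}(3,q)$. Conjugate groups clearly give isomorphic quotients. ∎

## 9. Proofs of the corollaries

*Corollary 1.* Take $n=\lfloor q^{1/3}\rfloor$. Then $n<d^{1/3}\le n+1$, so the right side of (1) is less than $d^{5/3}+d^{4/3}-2$. This gives the first assertion. If $q=n^3$, the right side of (1) equals $(n^3+1)(n^2-2)$. This is $2g-2$ for the Giulietti–Korchmáros curve, which is not covered by $\mathcal H$ [GK]. ∎

*Corollary 2.* Suppose $g/q^2\to c>0$, and fix $n\geq3$ with $1/(n+1)<2c$. For large $q$ the theorem applies, and (14) gives $c=1/(2s)$ for some $s\le n$. Conversely, for primes $q\equiv-1\pmod s$, the maximal curve $y^q+y=x^{(q+1)/s}$ has genus $\frac12(q-1)\big(\frac{q+1}s-1\big)$. The projective line gives the limit $0$. ∎

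*Corollary 3.* Apply the theorem with $n=3$, and use the known classification of subgroups of prime order in $\mathrm{PGU}(3,q)$ and of their quotient genera [CKT]. There is one conjugacy class of subgroups of order $2$. The classes of order $3$ are as follows, in the order of the table.

- For $q\equiv0\pmod 3$: the groups generated by a regular unipotent element, and by an elation.
- For $q\equiv1\pmod 3$: a single class.
- For $q\equiv2\pmod 3$: the group generated by $\operatorname{diag}(1,\omega,\omega^2)$, where $\omega$ is a primitive cube root of unity; a subgroup of a Singer group; and a group of homologies.

Their quotient genera are those listed, and they are distinct. ∎
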